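# A Finite Domain of Dependence for the Semiclassical Focusing Nonlinear Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the semiclassical limit of the focusing nonlinear Schrödinger equation for data $Ae^{iS/\hbar}$ of Sobolev regularity $H^s$, $1/2<s\le 3/2$. If two such data agree on an interval, we prove that the solutions differ by $O(\hbar^{s-1/2})$ in an $\hbar$-independent triangle over that interval. This holds although the limiting equations are elliptic and small perturbations can grow like $e^{ct/\hbar}$.

We deduce that the genus zero approximation is valid in a fixed neighborhood of every point at which the data are analytic, whatever their shape elsewhere. The data are not modified. For real data, local analyticity is also necessary. The exponent $s-1/2$ is sharp, and both estimates fail at $s=1/2$.

**Keywords:** focusing nonlinear Schrödinger equation, semiclassical limit, non-analytic data, domain of dependence.

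## 1. Introduction and Overview

### 1.1. Background.

We consider, as $\hbar\downarrow0$, the problem
$$i\hbar\psi_t+\tfrac{\hbar^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad \psi(x,0)=\psi_0(x)=A(x)e^{iS(x)/\hbar}.\tag{1.1}$$
A modulated plane wave, or genus zero wave, $\mathcal A e^{i\mathcal S/\hbar}$ formally approximates $\psi$ if
$$\mathcal S_t+\tfrac12\mathcal S_x^2=\mathcal A^2,\qquad \mathcal A_t+\mathcal S_x\mathcal A_x+\tfrac12\mathcal A\mathcal S_{xx}=0,\qquad(\mathcal A,\mathcal S)|_{t=0}=(A,S).\tag{1.2}$$
The characteristic speeds are $\mathcal S_x\pm i\mathcal A$, so this Cauchy problem is ill-posed.

Kamvissis, McLaughlin and Miller [KMM] treated $S=0$ and analytic, even, bell-shaped $A$. They replaced the data by a reflectionless soliton ensemble and proved the genus zero approximation with error $O(\hbar^{1/3})$ for $x\ne0$ and small $t\neq0$. They also obtained theta function asymptotics wherever a suitable complex phase exists. For $A_0\operatorname{sech}x$ with $A_0/\hbar$ an integer, the ensemble is the true solution. Later Riemann–Hilbert work covers $t=0$ [Mi], other analytic families [TVZ], the choice of contour [KR], the second caustic [LM] and the gradient catastrophe [BT].

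For unmodified data, Gérard [Ge], Thomann [Th] and Carles and Gallo [CG] justify the short-time WKB approximation. They require analyticity in a strip around the whole line or circle.

Much less is known without global analyticity. Clarke and Miller [CM] found numerically that the limit is very sensitive to complex singularities of the data. The square barrier was studied by Kamvissis [Ka] and by Jenkins and McLaughlin [JM], using its explicit scattering data. The results on smooth data surveyed in [FHK] concern the direct scattering problem.

We know of no general result for data analytic only on part of the line. The obstacle is that a distant singularity is felt at once. Its signal is typically of the size of a power of $\hbar$, which modulational instability could amplify to order one in a time of order $\hbar\log(1/\hbar)$. We show that this amplification does not occur.

### 1.2. Approach and summary of results.

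Fix $s\in(1/2,3/2]$. Let $\mathcal D(B,N)$ be the set of pairs $(A,S)$, with $A$ complex and $S$ real, such that
$$\|A\|_\infty\le B,\qquad \|S'\|_\infty\le B,\qquad \|A\|_{H^s}+\|S''\|_{H^{s-1}}\le N.$$
The pair may depend on $\hbar$. Our results are the following, with $c>0$ depending only on $s$.

1. **Domain of dependence** (Theorem 3.4). If two pairs in $\mathcal D(B,N)$ agree on $[x_0-d,x_0+d]$, the solutions differ at $(x_0,t)$ by $O(\hbar^{s-1/2})$ for $|t|\le cd/B$.
2. **Genus zero asymptotics under local analyticity** (Theorem 4.3). If the data are real near $x_0$, and $A,S'$ are holomorphic and bounded by $B$ in the disc $|x-x_0|<d$, then $\psi=\mathcal Ae^{i\mathcal S/\hbar}+O(\hbar^{s-1/2})$ at the same points. For $s=3/2$ the error is $O(\hbar)$.
3. **Consequences.** For real data, analyticity at $x_0$ is necessary and sufficient for a genus zero limit near $(x_0,0)$. For continuous piecewise analytic data, the approximation holds for short times outside wedges issuing from the singular points. The higher genus asymptotics known for $\operatorname{sech}x$ carry over to compactly supported data.
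4. **Sharpness** (Proposition 5.1). The exponent $s-1/2$ cannot be increased, and $s=1/2$ cannot be allowed.

Compared with the small-time theorem of [KMM], item 2 concerns the true solution and holds for all small $\hbar$. It includes $x=0$ and $t=0$, and it needs no symmetry, single hump, zero phase or global analyticity. We do not study the modified ensembles themselves, nor the solution inside the wedges.

### 1.3. Outline and method.

We never locate the $O(1/\hbar)$ eigenvalues that lie in a fixed disc. Section 2 shows that there is little spectrum outside that disc. Section 3 writes the difference of two solutions as an integral over the boundary of the disc and the real axis. On the circle, the Jost solutions of the two potentials are exponentially close to parallel. On the real axis, the propagators are unitary. Cauchy's theorem then suffices, and no Riemann–Hilbert problem has to be inverted. Section 4 applies the same estimate to a local approximate solution.

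Several ingredients have precedents. The exponential closeness is a semiclassical form of the easy half of the local Borg–Marchenko theorem [GS, Sa]. Using a fundamental solution inside a disc and Jost solutions outside is due to Zhou [Zh] and Bilman and Miller [BM]. Exterior Weyl functions are also used at fixed $\hbar$ in [KWXZ]. The moving frames come from adiabatic theory [Ne], the complex amplitude from Grenier [Gr], and exponentially accurate analytic WKB solutions from [Ge].

### 1.4. Special notation.

We write $\varepsilon=\hbar^{s-1/2}$, so that $\hbar\le\varepsilon$, and $\eta=\operatorname{Im}\lambda$. We set $g^*(\lambda)=\overline{g(\bar\lambda)}$. For matrices, $M^\sharp=\sigma_2M^*\sigma_2$, where the star acts entrywise and $\sigma_j$ are the Pauli matrices. If $M=M^\sharp$ and $\det M=1$, then $M$ is unitary for real $\lambda$. We fix $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$.

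The constants $C_0,c_0$ are absolute, while $c,R_0,K$ depend only on $s$. The constants $C$ and $\hbar_0$ depend only on $s,B,N,d$, and all statements are for $0<\hbar\le\hbar_0$. Expansions as $\lambda\to\infty$ are taken at fixed $\hbar$.

Problem (1.1) has a unique global solution in $C(\mathbb R;H^s)$, which conserves the $L^2$ norm. At fixed $\hbar$ the flow is continuous in $L^2$ and maps bounded sets of $H^\sigma$, $0\le\sigma\le1$, to bounded sets [Ts, Ca].

## 2. The Scattering Problem Outside a Fixed Disc

In this section $(A,S)\in\mathcal D(1,N)$ and $\psi_0\in C_c^\infty$.

### 2.1. The Lax pair and moving frames.

Equation (1.1) is the compatibility condition of $\hbar j_x=Xj$ and $\hbar j_t=Vj$, where
$$X=\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix},\qquad V=\lambda X+\frac i2\begin{pmatrix}|\psi|^2&\hbar\psi_x\\ \hbar\bar\psi_x&-|\psi|^2\end{pmatrix}.$$
Both matrices are traceless and invariant under $\sharp$.

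We use the following standard facts [FT]. For $\eta\ge0$ there are Jost solutions $j^L\sim e^{-i\lambda x/\hbar}e_1$ as $x\to-\infty$ and $j^R\sim e^{i\lambda x/\hbar}e_2$ as $x\to+\infty$. They are holomorphic in $\lambda$, entire at $t=0$, and of unit length for real $\lambda$. The matrix $(j^L,j^R)e^{-i\lambda^2t\sigma_3/\hbar}$ solves both equations of the pair. Uniformly for $\eta\geq0$,
$$(j^L,j^R)(0,t)=I+\frac1{2i\lambda}\begin{pmatrix}\cdot&\psi(0,t)\\ \overline{\psi(0,t)}&\cdot\end{pmatrix}+O(\lambda^{-2}),\tag{2.1}$$
where the diagonal coefficients will not matter. The function $a=\det(j^L,j^R)$ tends to $1$ at infinity, and $1-|a|^2$ is a Schwartz function on $\mathbb R$. The zeros $\lambda_k$ of $a$ in $\eta>0$, counted with multiplicity, are the eigenvalues.

For a scalar function $f$ with $|f|,|f^*|\le1/4$, define the frame
$$T[f]=(1+ff^*)^{-1/2}\begin{pmatrix}1&-f^*\\f&1\end{pmatrix}.$$
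It satisfies $T=T^\sharp$ and $\det T=1$. Let $Y$ be traceless and let $D$ be $\partial_x$ or $\partial_t$. Put
$$r_Y=\hbar Df-Y_{21}+2Y_{11}f+Y_{12}f^2,\qquad \mu_Y=Y_{11}+Y_{12}f.$$
Then
$$(\hbar D-Y)\binom1f=-\mu_Y\binom1f+r_Ye_2.\tag{2.2}$$

**Lemma 2.1.** *If $Y=Y^\sharp$, then*
$$T^{-1}YT-\hbar T^{-1}DT=\begin{pmatrix}-i\omega&\kappa^*\\-\kappa&i\omega\end{pmatrix},\qquad\kappa=\frac{r_Y}{1+ff^*},\tag{2.3}$$
*where $\omega=\omega^*$ is given by*
$$-i\omega=Y_{11}+\tfrac12(Y_{12}f-Y_{12}^*f^*)-\tfrac12(f^*\kappa-f\kappa^*).\tag{2.4}$$

*Proof.* By (2.2), the first column of the left side of (2.3) has entries $e=\mu_Y+\frac\hbar2D\log(1+ff^*)-f^*\kappa$ and $-\kappa$. The matrix is traceless and invariant under $\sharp$. This determines the second column and shows that $e=-e^*$. Hence $e=(e-e^*)/2$, which is (2.4). $\square$

### 2.2. Frames for Sobolev data.

We now take $Y=X$ at $t=0$.

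**Lemma 2.2.** *There is $R_0\ge1$ such that for every $R\ge R_0$ one can find $f(x,\lambda)$ with the following properties. It is $C^1$ and compactly supported in $x$, holomorphic for $|\lambda|>R$, and satisfies $|f|\le1/4$ and $f=O(1/\lambda)$. Moreover $|\omega-\lambda|\le C_0/|\lambda|\le1$, and $\kappa_0(x)=\sup_{|\lambda|\ge2R}|\kappa(x,\lambda)|$ satisfies*
$$m:=\hbar^{-1}\|\kappa_0\|_2^2\le C\varepsilon^2R^{-2s}.\tag{2.5}$$

*Proof.* With $f=e^{-iS/\hbar}F$ we have
$$r_X=e^{-iS/\hbar}\big(\hbar F'-2i\lambda F+\mathcal N(F)\big),\qquad \mathcal N(F)=\bar A-iS'F+AF^2.$$
For $|\lambda|\ge R$, let $P$ and $L_\lambda$ be the Fourier multipliers with symbols $\zeta(2\hbar k/R)$ and $\zeta(2\hbar k/R)/(2i\lambda-i\hbar k)$. As a function of $\hbar k/R$, $\lambda$ times the second symbol stays in a bounded subset of $C_c^\infty$. The two kernels therefore have $L^1$ norms at most $C_0$ and $C_0/|\lambda|$.

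We solve $F=L_\lambda\mathcal N(F)$ by iteration from $0$. On the unit ball of $L^\infty$, the map $\mathcal N$ is bounded by $3$ and has Lipschitz constant $3$. For $R_0\ge12C_0$ the iterates converge uniformly. The limit is holomorphic in $\lambda$, and $|F|\le3C_0/|\lambda|$.

On the same ball, the product estimate $\|gF\|_{H^s}\le C_s(\|g\|_\infty\|F\|_{H^s}+\|g'\|_{H^{s-1}}\|F\|_\infty)$ gives
$$\|\mathcal N(F)\|_{H^s}\le C_s(\|F\|_{H^s}+N),$$
after enlarging $C_s$. If $R_0\ge2C_0C_s$, all the iterates, and hence $F$, have $H^s$ norm at most $N$. Since $r_X=e^{-iS/\hbar}(1-P)\mathcal N(F)$, we obtain
$$|r_X|\le C_0,\qquad\|r_X(\cdot,\lambda)\|_2\le C(\hbar/R)^s.$$

To obtain compact support, multiply $f$ by $\chi=\zeta(x/\ell)$, with $\chi=1$ on the support of $\psi_0$. The residual becomes $\chi r_X+\hbar\chi'f$, and the bounds persist for large $\ell$.

The residual is bounded and holomorphic for $|\lambda|>R$. By Poisson's formula, its supremum over $|\lambda|\ge2R$ is at most three times the mean of $|r_X|$ over $|\lambda|=R$. This gives (2.5). The bound on $\omega$ follows from (2.4), after enlarging $R_0$. $\square$

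We take $\hbar_0$ so small that $m\le1$ for all $R\ge R_0$.

### 2.3. Estimates of the spectrum.

Renormalize the Jost solutions at $t=0$ by
$$p=j^Le^{i\lambda x/\hbar}\exp\Big(\frac i\hbar\int_{-\infty}^x(\omega-\lambda)\Big),\qquad q=j^Re^{-i\lambda x/\hbar}\exp\Big(\frac i\hbar\int_x^\infty(\omega-\lambda)\Big).$$
Then
$$\hbar p'=(X+i\omega)p,\qquad\hbar q'=(X-i\omega)q.\tag{2.6}$$
The Wronskian $W=\det(p,q)$ does not depend on $x$. It has the same zeros as $a$, and $|W|=|a|$ for real $\lambda$. Let $\Omega_R=\{|\lambda|>4R,\ \eta>0\}$.

**Lemma 2.3.** *In $\Omega_R$ we have $\operatorname{Im}\omega\ge\eta/2$ and*
$$|p|,|q|\le C_0,\qquad|W|\le e^{m\eta/|\lambda|^2},\qquad|W-1|\le2m/\eta.$$

*Proof.* Suppose $g$ is holomorphic and bounded by $M$ for $|\lambda|>2R$. Cauchy's estimate in the variable $2R/\lambda$ gives
$$|g(\lambda)-g(\bar\lambda)|\le8MR\eta/|\lambda|^2\quad\text{in }\Omega_R.\tag{2.7}$$
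With $g=\omega-\lambda$ this proves $\operatorname{Im}\omega\ge\eta/2$. With $g=\kappa$ it gives $|\kappa^*-\bar\kappa|\le2\kappa_0\eta/|\lambda|$.

The vector $v=T^{-1}p$ equals $e_1$ far to the left and satisfies
$$\hbar v_1'=\kappa^*v_2,\qquad\hbar v_2'=-\kappa v_1+2i\omega v_2.$$
Therefore
$$\frac\hbar2(|v|^2)'\le\eta\Big(\frac{2\kappa_0}{|\lambda|}|v_1||v_2|-|v_2|^2\Big)\le\frac{\eta\kappa_0^2}{|\lambda|^2}|v|^2,$$
and $|v|\le e^{m\eta/|\lambda|^2}\le2$. The same argument from the right bounds $T^{-1}q$.

Far to the right, $T=I$ and $q=e_2$, so $W=v_1(+\infty)$. This gives the bound on $|W|$. Duhamel's formula and Young's inequality give $\|v_2\|_2\le2\|\kappa_0\|_2/\eta$. Hence $|W-1|\le\hbar^{-1}\|\kappa_0\|_2\|v_2\|_2\le2m/\eta$. $\square$

Define the spectral mass outside a disc by
$$\nu(\rho)=2\sum_{|\lambda_k|\ge\rho}\operatorname{Im}\lambda_k+\frac1\pi\int_{|\xi|\ge\rho}\log\frac1{|a(\xi)|}\,d\xi.$$
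Eigenvalues outside the disc cannot be excluded, and they will produce poles. We shall cancel these with the function
$$h(\lambda)=\prod_{|\lambda_k|\ge8R_0}\frac{\lambda-\lambda_k}{\lambda-\bar\lambda_k}\;\exp\Big(\frac1{\pi i}\int_{|\xi|\ge8R_0}\frac{\log|a(\xi)|}{\xi-\lambda}\,d\xi\Big).$$
It is holomorphic and bounded by $1$ in the whole upper half-plane, and it tends to $1$ uniformly at infinity. Put $K=16R_0$ and $\Omega=\{|\lambda|>K,\ \eta>0\}$.

**Lemma 2.4.** *For $R\ge R_0$ we have $\nu(8R)\le C\varepsilon^2R^{-2s}$. Furthermore,*
$$\int_{|\xi|>K}(1-|a|^2)^{1/2}d\xi\le C\varepsilon,\qquad\|1-h\|^2_{L^2(\mathbb R)}\le C\varepsilon^2.\tag{2.8}$$
*If $W$ is built with $R=R_0$, then $|h|\le e^2|W|$ in $\Omega$.*

*Proof.* The function $W_0=We^{-im/\lambda}$ is bounded by $1$ in $\Omega_R$. It is holomorphic across the boundary and tends to $1$ at infinity. The map $z=\lambda+16R^2/\lambda$ takes $\Omega_R$ onto the upper half-plane. If $z_k$ are the images of the zeros, the Poisson–Jensen formula reads
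$$\log\frac1{|W_0|}=\sum_k\log\Big|\frac{z-\bar z_k}{z-z_k}\Big|+\frac1\pi\int_{\mathbb R}\frac{\operatorname{Im}z}{|z-z'|^2}\log\frac1{|W_0(z')|}\,dz'.\tag{2.9}$$
Multiply by $\operatorname{Im}z$ and let $z\to i\infty$. Since $|W-1|\le2m/\eta$, we find
$$2\sum_k\operatorname{Im}z_k+\frac1\pi\int_{\mathbb R}\log\frac1{|W_0|}\,dz'\le3m.\tag{2.10}$$
All terms are nonnegative. For $|\lambda|\ge8R$ we have $\operatorname{Im}z\ge3\eta/4$, and $dz/d\lambda\ge3/4$ on the real axis. Hence $\nu(8R)\le4m$.

Next, $1-|a|^2\le2\log(1/|a|)$. By Cauchy–Schwarz, the set $8R\le|\xi|\le16R$ contributes at most $C\varepsilon R^{1/2-s}$ to the first integral in (2.8). Sum over $R=2^jR_0$, using $s>1/2$.

For the second bound, $|1-h|^2\le2\operatorname{Re}(1-h)$. The function $\operatorname{Re}(1-h)$ is the Poisson integral of its nonnegative boundary values, so
$$\int_{\mathbb R}\operatorname{Re}(1-h)=\pi\lim_{y\to\infty}y\operatorname{Re}(1-h(iy))=\pi\nu(8R_0).$$

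Finally let $R=R_0$. Split the right side of (2.9) as $P_1+P_2$, where $P_1$ collects the zeros and boundary points with $|\lambda|\ge8R$. Green's function and harmonic measure increase with the domain. Comparing $\Omega_R$ with the half-plane gives $P_1\le\log(1/|h|)$.

The sources of $P_2$ lie in $|z'|\le10R$, while $|z|\ge15R$ in $\Omega$. Thus $|z-z'|\ge|z|/3$. Using (2.10) and
$$\log\Big|\frac{z-\bar z_k}{z-z_k}\Big|\le\frac{2\operatorname{Im}z\operatorname{Im}z_k}{|z-z_k|^2},$$
we get $P_2\le27m/|z|\le2$. Hence $|W|\ge|W_0|\ge e^{-2}|h|$. $\square$

From now on $p,q,W$ are built with $R=R_0$. They are evaluated at $x=0$ unless stated otherwise.

## 3. Comparison of Two Solutions

### 3.1. The propagator and reference systems.

Let $U(\lambda;t)$ solve $\hbar U_t=V(0,t)U$ with $U(\lambda;0)=I$. It is entire, $\det U=1$ and $U=U^\sharp$. The next bound needs no pointwise control of $\psi$.

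**Lemma 3.1.** *For $\eta\ge0$ and every $\ell>0$,*
$$\|U\|\le\exp\Big[\frac\eta\hbar\Big(2\ell+2|\lambda||t|+\frac{|t|\,\|\psi_0\|_2}{\sqrt\ell}\Big)\Big].$$

*Proof.* The Hermitian part of $X$ has norm $\eta$, and that of $V$ has norm at most $\eta(2|\lambda|+|\psi|)$. By conservation of mass and averaging, some $y\in[0,\ell]$ satisfies
$$\Big|\int_0^t|\psi(y,t')|\,dt'\Big|\le|t|\,\|\psi_0\|_2/\sqrt\ell.$$
By compatibility, $U$ can be computed along the path $(0,0)\to(y,0)\to(y,t)\to(0,t)$. Apply Gronwall's inequality on each segment. $\square$

In particular, let $\gamma>0$ and $\|\psi_0\|_2\le3$. Taking $\ell=\gamma/4$ gives
$$\|U\|\le e^{\gamma\eta/\hbar}\quad\text{on }\Gamma:=\{|\lambda|=K,\ \eta\ge0\},\quad\text{for }|t|\le c(\gamma,K).\tag{3.1}$$

**Definition 3.2.** A *reference system* at time $t$ with value $\tilde\psi\in\mathbb C$ consists of the following.

1. Vectors $\tilde p,\tilde q$, holomorphic in $\Omega$, continuous on its closure, and bounded by $C$. They have unit length for real $\lambda$, and $(\tilde p,\tilde q)=I+O(1/\lambda)$. Their determinant $\tilde W$ satisfies $\int_{|\xi|>K}(1-|\tilde W|^2)^{1/2}d\xi\le C\varepsilon$.
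2. A function $\tilde h$, holomorphic and bounded by $1$ for $\eta>0$, and tending to $1$ uniformly at infinity. It satisfies $\|1-\tilde h\|_{L^2(\mathbb R)}^2\le C\varepsilon$, and $|\tilde h|\le C|\tilde W|$ in $\Omega$.
3. Matrices $\tilde U_{\rm in}$ and $\tilde U_{\rm out}$, holomorphic near $|\lambda|\le K$ and $K\le|\lambda|<\infty$ respectively. They have determinant one and are invariant under $\sharp$. The matrix $\tilde M=\tilde U_{\rm out}(\tilde p,\tilde q)e^{i\lambda^2t\sigma_3/\hbar}$ has an expansion of the form (2.1) in $\Omega$, with $\tilde\psi$ in place of $\psi(0,t)$.

An exact solution as in Section 2 gives a reference system with value $\psi(0,t)$: take $p,q,h$, and take $U$ for both matrices. Conditions 1 and 2 follow from Lemmas 2.3 and 2.4. Condition 3 follows from (2.1), because $p$ and $q$ differ from the Jost solutions by scalar factors $1+O(1/\lambda)$ that are holomorphic at infinity.

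### 3.2. Estimating the difference.

**Proposition 3.3.** *Let $\psi$ be as in Section 2, and let a reference system with value $\tilde\psi$ be given. Suppose that for some $\gamma=\gamma(s)>0$ we have, on $\Gamma$,*
$$|\det(p,\tilde p)|+|\det(q,\tilde q)|+\|\tilde U_{\rm out}-\tilde U_{\rm in}\|\le Ce^{-3\gamma\eta/\hbar},\tag{3.2}$$
$$\|U\|+\|\tilde U_{\rm in}\|+\|\tilde U_{\rm out}\|\le Ce^{\gamma\eta/\hbar}.\tag{3.3}$$
*Then $|\psi(0,t)-\tilde\psi|\le C\varepsilon$.*

*Proof.* Let $\Pi$ be the projection onto $p$ along $q$, so that $\Pi\xi=p\det(\xi,q)/W$. Define $\tilde\Pi$ in the same way, and put
$$G=\Pi\tilde\Pi+(I-\Pi)(I-\tilde\Pi),\qquad H=1-(1-h\tilde h)^2.$$
We have $|H|\le3|h\tilde h|$. Hence $|H|\le3$ everywhere and $|H|\le C|W\tilde W|$ in $\Omega$. It follows that $HG$ is bounded and holomorphic in $\Omega$. Also
$$\int_{\mathbb R}|H-1|=\|1-h\tilde h\|_2^2\le C\varepsilon.\tag{3.4}$$
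In the upper half-plane define
$$Z=\begin{cases}H\,U\,G\,\tilde U_{\rm out}^{-1},&|\lambda|>K,\\ H\,U\,\tilde U_{\rm in}^{-1},&|\lambda|<K.\end{cases}$$
Extend $Z$ to the lower half-plane by $Z=Z^\sharp$. It is holomorphic off the real axis and the circle $|\lambda|=K$, and it is bounded on bounded sets.

*Behavior at infinity.* We have $G=(p,q)\Delta(\tilde p,\tilde q)^{-1}$, where
$$\Delta=W^{-1}\operatorname{diag}\big(\det(\tilde p,q),\det(p,\tilde q)\big)=I+O(1/\lambda).$$
Let $M=U(p,q)e^{i\lambda^2t\sigma_3/\hbar}$. The diagonal exponentials cancel, and $Z=HM\Delta\tilde M^{-1}$ in $\Omega$. By (2.1) and the symmetry of $Z$,
$$Z_{12}=\frac{\psi(0,t)-\tilde\psi}{2i\lambda}+o(1/\lambda)$$
uniformly in both half-planes. Cauchy's theorem gives
$$\pi|\psi(0,t)-\tilde\psi|\le\int_{\mathbb R\cup\{|\lambda|=K\}}\|Z_+-Z_-\|\,|d\lambda|,\tag{3.5}$$
where $Z_\pm$ are the two boundary values. We estimate the jump on each part of the contour.

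*The circle.* We have
$$(G-I)\tilde p=-q\,\frac{\det(p,\tilde p)}W,\qquad(G-I)\tilde q=-p\,\frac{\det(\tilde q,q)}W.$$
So (3.2) gives $\|H(G-I)\|\le Ce^{-3\gamma\eta/\hbar}$ on $\Gamma$. The jump there is
$$U\,H(G-I)\,\tilde U_{\rm out}^{-1}+HU\big(\tilde U_{\rm out}^{-1}-\tilde U_{\rm in}^{-1}\big).$$
For $2\times2$ matrices of determinant one, the inverse is the adjugate, which is a linear isometry. By (3.2) and (3.3) the jump is at most $Ce^{-\gamma\eta/\hbar}$. Its integral is $O(\hbar)$. The lower semicircle contributes the same amount.

*The interval $(-K,K)$.* Here $U\tilde U_{\rm in}^{-1}$ is unitary and invariant under $\sharp$. The jump has norm $|H-\bar H|\le2|H-1|$, and (3.4) applies.

*The rest of the real axis.* The matrices $U$ and $\tilde U_{\rm out}$ are unitary, so the jump has norm $\|HG-\bar HG^\sharp\|$. Let $\Pi_0$ and $\tilde\Pi_0$ be the orthogonal projections onto $p$ and $\tilde p$, and let $G_0$ be formed from them as $G$ was. Since $\Pi_0^\sharp=I-\Pi_0$, and likewise for $\tilde\Pi_0$, we have $G_0^\sharp=G_0$. Also $\|G_0\|\le1$.

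The vectors $p,q$ have unit length. With $\delta=(1-|W|^2)^{1/2}$, this gives $\|\Pi\|=1/|W|$ and $\|\Pi-\Pi_0\|=\delta/|W|$. The same holds with tildes. From $2G=I+(2\Pi-I)(2\tilde\Pi-I)$ we obtain
$$\|G-G_0\|\le C(\delta+\tilde\delta)/|W\tilde W|.$$
The jump is therefore at most $C(\delta+\tilde\delta)+2|H-1|$. Its integral is $O(\varepsilon)$ by (2.8), condition 1 and (3.4).

Inserting the three estimates in (3.5) proves the proposition. $\square$

### 3.3. The domain of dependence.

**Theorem 3.4 (Finite domain of dependence).** *Let $1/2<s\le3/2$. There is $c=c(s)>0$ with the following property. If $(A,S)$ and $(\tilde A,\tilde S)$ belong to $\mathcal D(B,N)$ and agree on $[x_0-d,x_0+d]$, then the solutions of (1.1) satisfy*
$$|\psi(x_0,t)-\tilde\psi(x_0,t)|\le C\hbar^{s-1/2}\qquad\text{for }|t|\le cd/B.$$

*Proof.* Suppose first that $\|A\|_2^2,\|\tilde A\|_2^2\le9B^2d$. The substitution
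$$\psi(x,t)=B\,\Psi\big((x-x_0)/d,\ Bt/d\big)$$
preserves (1.1), with $\hbar$ replaced by $\hbar/(Bd)$ and $S$ by $S/(Bd)$. We may thus assume that $x_0=0$, $B=d=1$, and that both $L^2$ norms are at most $3$.

Mollify $A,\tilde A,S,\tilde S$, and cut off the amplitudes far away. The new pairs lie in $\mathcal D(1,CN)$ and agree on $[-1/2,1/2]$. At fixed $\hbar$, the new data converge to the old in $L^2$ and stay bounded in $H^{\min(s,1)}$. The same is true of the solutions at time $t$, which therefore converge uniformly. So it suffices to treat data in $C_c^\infty$ that agree on $[-1/2,1/2]$.

Use the reference system of $\tilde\psi$. On $[-1/2,1/2]$ the two matrices $X$ coincide, and (2.6) gives
$$\hbar\,\partial_x\det(p,\tilde p)=i(\omega+\tilde\omega)\det(p,\tilde p).$$
Since $\operatorname{Im}(\omega+\tilde\omega)\ge\eta$, integration from $-1/2$ to $0$ yields $|\det(p,\tilde p)|\le Ce^{-\eta/(2\hbar)}$ at $x=0$. Integration from $1/2$ gives the same bound for $\det(q,\tilde q)$. Thus (3.2) holds with $\gamma=1/6$, and (3.3) follows from (3.1) for $|t|\le c$. Proposition 3.3 proves the theorem in this case.

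In general, let $d_j=2^jd$ and $A_j=\zeta((x-x_0)/d_j)A$. The amplitudes $A_j$ and $A_{j+1}$ agree for $|x-x_0|\le d_j$, and their squared $L^2$ norms are at most $8B^2d_j$. The case already proved compares their solutions. It also compares $A_J$ with $A$, once $9B^2d_J\ge N^2$. Do the same for $\tilde A$, and compare $A_0$ with $\tilde A_0$. Each comparison holds for $|t|\le cd/B$, and their number depends only on $B,N,d$. $\square$

**Corollary 3.5.** *Let $\psi_{\rm SY}$ be the solution with data $A_0\operatorname{sech}x$. Suppose that $(A,0)\in\mathcal D(B,N)$ and $A=A_0\operatorname{sech}x$ on $[-L,L]$. Then $\psi-\psi_{\rm SY}=O(\hbar^{s-1/2})$ on compact subsets of $\{|x|+B|t|/c<L\}$.*

*Proof.* Apply Theorem 3.4 with $x_0=x$ and $d=L-|x|$. $\square$

◁ **Remark:** Theorem 3.4 requires no description of either solution, so it remains valid after wave breaking. Take $s=3/2$, and let $L$ be large with $B$ fixed. At any point where [KMM] gives a theta function formula for $\psi_{\rm SY}$, the same formula holds with the same $O(\hbar^{1/3})$ error, along the same sequence of $\hbar$, for all data in Corollary 3.5. These include data of compact support. ▷

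## 4. The Genus Zero Approximation

In Sections 4.1 and 4.2, $A$ and $S'$ are holomorphic and bounded by $1$ in $|x|<1$, and real for real $x$. Such functions need not extend analytically along the line, so we have no global analytic solution to compare with. We build a reference system from local information instead.

### 4.1. A local approximate solution.

**Lemma 4.1.** *There are absolute constants $t_0,c_0>0$ and functions $b^\pm,u,\phi$, holomorphic for $|x|<1/4$ and $|t|<t_0$, with the following properties.*

1. *The functions $b^\pm,b^\pm_x,u$ are bounded by $C_0$. For real $(x,t)$, $\phi$ is real and $b^-=\overline{b^+}$.*
2. *$\phi_x=u$ and $\phi_t=b^+b^--u^2/2$. At $t=0$, $b^\pm=A$ and $\phi=S$.*
3. *$\mathcal E^\pm:=b^\pm_t+ub^\pm_x+\frac12u_xb^\pm\mp\frac{i\hbar}2b^\pm_{xx}=O(e^{-c_0/\hbar})$.*
4. *Problem (1.2) has a holomorphic solution on the same set, and for real $(x,t)$,*
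$$\tilde\psi:=b^+e^{i\phi/\hbar}=\mathcal Ae^{i\mathcal S/\hbar}+O(\hbar).$$

*Proof.* For $g=\sum g_kx^k$ put $\|g\|_\rho=\sum|g_k|\rho^k$, with $1/4\le\rho\le1/2$. These are algebra norms, $\|g'\|_{\rho'}\le\|g\|_\rho/(\rho-\rho')$, and $\|A\|_{1/2},\|S'\|_{1/2}\le2$.

Let $\pi_n$ be truncation at degree $n=\lfloor1/\hbar\rfloor$, and put $E=\hbar\partial_x\pi_n$. Then $\|Eg\|_\rho\le4\|g\|_\rho$. Consider
$$b_t^\pm+ub_x^\pm+\tfrac12u_xb^\pm=\pm\tfrac i2\partial_xEb^\pm,\qquad u_t+uu_x=(b^+b^-)_x,\tag{4.1}$$
with data $(A,A,S')$. This has the form $y_t=\mathcal F(y)$, with $\mathcal F$ polynomial and $\mathcal F(0)=0$. On a fixed ball,
$$\|\mathcal F(y)-\mathcal F(\tilde y)\|_{\rho'}\le\frac{C_0\|y-\tilde y\|_\rho}{\rho-\rho'},$$
uniformly in $\hbar$. Under these hypotheses the abstract Cauchy–Kovalevskaya theorem [Ni] gives a unique solution, holomorphic for $|t|<t_0$, with $\|y\|_{7/16}\le C_0$. The constants depend only on the bounds above. The same argument with $E=0$ gives $(\mathcal A,\mathcal A,\mathcal S_x)$.

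Define $\phi=S+\int_0^t(b^+b^--u^2/2)$, and define $\mathcal S$ likewise. Properties 1 and 2 follow, the reality statements by uniqueness. Property 3 holds because $\mathcal E^\pm=\mp\frac{i\hbar}2\partial_x^2(1-\pi_n)b^\pm$.

For property 4 we use a linear estimate. Suppose $y_t=\Lambda y+g$ and $y(0)=0$, where $\|\Lambda y\|_{\rho'}\le C_0\|y\|_\rho/(\rho-\rho')$ and $y$ is bounded at radius $\rho_2$. Fix $\rho_1<\rho_2$. Dividing $[\rho_1,\rho_2]$ into $k$ equal steps bounds the $k$th term of the Neumann series by
$$\Big(\frac{eC_0|t|}{\rho_2-\rho_1}\Big)^k|t|\sup\|g\|_{\rho_2}.$$
The remainder tends to zero in the same way. After decreasing $t_0$, we get $\|y\|_{\rho_1}\le C_0\sup\|g\|_{\rho_2}$.

Write $b^\pm=\alpha\pm i\beta$. Then $\beta$ solves such an equation with source $\frac12\partial_xE\alpha=O(\hbar)$, so $\beta=O(\hbar)$ at a slightly smaller radius. Next, $(\alpha-\mathcal A,\,u-\mathcal S_x)$ solves such a system with source $(-\frac12\partial_xE\beta,\,(\beta^2)_x)=O(\hbar^2)$. Hence $b^+=\mathcal A+O(\hbar)$ and $\phi=\mathcal S+O(\hbar^2)$ at radius $1/4$. $\square$

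### 4.2. A frame for both equations of the Lax pair.

Let $\tilde X,\tilde V$ be the Lax matrices of $\tilde\psi$. The gauge change $j=e^{i\phi\sigma_3/(2\hbar)}\hat j$ turns them into
$$\hat X=\begin{pmatrix}-i(\lambda+\frac u2)&b^+\\-b^-&i(\lambda+\frac u2)\end{pmatrix},\qquad\hat V=\Big(\lambda-\frac u2\Big)\hat X+\frac{i\hbar}2\begin{pmatrix}0&b_x^+\\b_x^-&0\end{pmatrix}.$$
These are holomorphic in $(x,t)$. A direct calculation using the second equation of (4.1) gives
$$\hbar\hat X_t-\hbar\hat V_x+[\hat X,\hat V]=\hbar\begin{pmatrix}0&\mathcal E^+\\-\mathcal E^-&0\end{pmatrix}.\tag{4.2}$$

**Lemma 4.2.** *Increase $R_0$ and decrease $c_0$ if necessary. There is $F(x,t,\lambda)$, holomorphic for $|x|\le1/8$, $|t|<t_0$ and $|\lambda|\ge R_0$, such that*
$$|F|\le C_0/|\lambda|\le1/4,\qquad F=\frac{b^-}{2i\lambda}+O(\lambda^{-2}),\qquad|r_{\hat X}|\le C_0e^{-c_0/\hbar}.$$
*Moreover, $r_{\hat V}=O(e^{-c_0/\hbar})$ for $x=0$, $|t|\le t_0/2$ and $|\lambda|=K$.*

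*Proof.* Put $F_0=0$ and
$$F_{k+1}=\frac{\hbar\partial_xF_k+b^--iuF_k+b^+F_k^2}{2i\lambda}.$$
Let $|\cdot|_k$ be the supremum over $|x|<1/4-k\hbar$. Cauchy's estimate gives $|\hbar\partial_xg|_{k+1}\le|g|_k$. By induction, for $|\lambda|\ge R_0\ge4C_0$,
$$|F_k|_k\le C_0/|\lambda|,\qquad|F_{k+1}-F_k|_{k+1}\le(C_0/|\lambda|)^{k+1}.$$
Take $F=F_k$ with $k=\lfloor1/(16\hbar)\rfloor$. Since $r_{\hat X}=2i\lambda(F_{k+1}-F_k)$, the first assertions follow.

Now apply the commutator $[\hbar\partial_x-\hat X,\hbar\partial_t-\hat V]$ to $(1,F)^T$, and multiply on the left by $(-F,1)$. By (2.2) and (4.2),
$$(\hbar\partial_x+2\mu_{\hat X})r_{\hat V}=(\hbar\partial_t+2\mu_{\hat V})r_{\hat X}-\hbar(\mathcal E^-+F^2\mathcal E^+).$$
Let $|\lambda|=K$ and $|t|\le t_0/2$. Cauchy's estimate in $t$ shows that the right side is $O(e^{-c_0/\hbar})$ and that $r_{\hat V}$ is bounded. Also $|\mu_{\hat X}|\ge1$ if $R_0$ is large. If $M_k$ is the supremum of $|r_{\hat V}|$ over $|x|\le1/8-k\hbar$, it follows that
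$$M_{k+1}\le\tfrac12M_k+Ce^{-c_0/\hbar}.$$
After $\lfloor1/(8\hbar)\rfloor$ steps we obtain the last assertion. $\square$

### 4.3. Small-time asymptotics.

**Theorem 4.3 (Genus zero asymptotics for locally analytic data).** *Let $1/2<s\le3/2$ and $(A,S)\in\mathcal D(B,N)$. Suppose that $A$ is real on $(x_0-d,x_0+d)$, and that $A$ and $S'$ extend holomorphically to $|x-x_0|<d$ with modulus at most $B$. Then (1.2) has a real-analytic solution for $|x-x_0|<d/4$ and $|t|\le cd/B$, where $c=c(s)>0$. For these $t$,*
$$\big|\psi(x_0,t)-\mathcal A(x_0,t)e^{i\mathcal S(x_0,t)/\hbar}\big|\le C\hbar^{s-1/2}.$$

The constants do not depend on $x_0$. Applying the theorem at nearby points, with $d/2$ in place of $d$, gives the estimate uniformly in a fixed neighborhood of $(x_0,0)$.

*Proof.* Rescale so that $x_0=0$ and $B=d=1$. By Theorem 3.4 we may replace $A$ by $\zeta(4x)A$. Then $\psi_0\in C_c^\infty$ and $\|\psi_0\|_2\le1$. Also $\psi_0=\tilde\psi(\cdot,0)$ for $|x|<1/4$, where $\tilde\psi$ is built from the original germs as in Lemma 4.1.

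For real $(x,t)$ put $\tilde f=e^{-i\phi/\hbar}F$ and $\tilde T=T[\tilde f]$. The residuals of $\tilde f$ for $\tilde X,\tilde V$ are those of $F$ for $\hat X,\hat V$, multiplied by $e^{-i\phi/\hbar}$. Define
$$(\tilde p,\tilde q)=\tilde T|_{t=0},\qquad\tilde h=1.$$
Since $\tilde W=1$, conditions 1 and 2 of Definition 3.2 hold.

At $x=0$, let $\tilde U_{\rm in}$ solve $\hbar\partial_t\tilde U_{\rm in}=\tilde V\tilde U_{\rm in}$ with initial value $I$. Set
$$\tilde U_{\rm out}=\tilde T(t)\exp\Big(-\frac{i\sigma_3}\hbar\int_0^t\theta\Big)\tilde T(0)^{-1},\qquad-i\theta=\tilde V_{11}+\tfrac12\big(\tilde V_{12}\tilde f-\tilde V_{12}^*\tilde f^*\big).$$
Then $\theta=\theta^*$, so $\tilde U_{\rm out}$ is invariant under $\sharp$. Because $\tilde f=\overline{\tilde\psi}/(2i\lambda)+O(\lambda^{-2})$, the constant terms in $\theta$ cancel and $\theta=\lambda^2+O(1/\lambda)$. Hence $\tilde M$ equals $\tilde T(t)$ times a diagonal matrix $I+O(1/\lambda)$. This proves condition 3, with value $\tilde\psi(0,t)$.

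It remains to check (3.2) and (3.3). Take $\gamma=\min(1/24,\,c_0/(5K))$. By Lemmas 2.1 and 4.2, on $\Gamma$,
$$\hbar\partial_t\tilde U_{\rm out}=\big(\tilde V+O(e^{-c_0/\hbar})\big)\tilde U_{\rm out}.$$
The Hermitian part of $\tilde V$ has norm at most $(2K+C_0)\eta$. For $|t|\le c$, Gronwall's inequality and (3.1) give (3.3). Duhamel's formula and $\eta\le K$ give
$$\|\tilde U_{\rm out}-\tilde U_{\rm in}\|\le C\hbar^{-1}e^{(\gamma K-c_0)/\hbar}\le Ce^{-3\gamma\eta/\hbar}.$$

Finally, let $t=0$ and $|x|\le1/8$, so that $\tilde X=X$. Let $\tilde\omega,\tilde\kappa$ be given by Lemma 2.1 for this frame. Then $\tilde\kappa=O(e^{-c_0/\hbar})$, and $|\tilde\omega-\lambda|\le1$ for $|\lambda|\ge R_0$ if $R_0$ is large. By (2.7), $\operatorname{Im}\tilde\omega\ge\eta/2$ on $\Gamma$. From (2.3) we have $\hbar\tilde p'=(X+i\tilde\omega)\tilde p+\tilde\kappa\tilde q$, and so
$$\hbar\,\partial_x\det(p,\tilde p)=i(\omega+\tilde\omega)\det(p,\tilde p)+O(e^{-c_0/\hbar}).$$
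Integration from $-1/8$ to $0$ gives
$$|\det(p,\tilde p)|\le Ce^{-\eta/(8\hbar)}+C\hbar^{-1}e^{-c_0/\hbar}\le Ce^{-3\gamma\eta/\hbar}.$$
Integration from $1/8$ treats $\det(q,\tilde q)$ in the same way.

Proposition 3.3 now gives $\psi(0,t)=\tilde\psi(0,t)+O(\varepsilon)$. Property 4 of Lemma 4.1 completes the proof. $\square$

**Corollary 4.4 (Characterization of the genus zero points).** *Let $S=0$, and let $A\in H^s$ be real and independent of $\hbar$, with $A(x_0)\ne0$. The following are equivalent.*

1. *$A$ is real-analytic near $x_0$.*
2. *On some rectangle $(x_0-\delta,x_0+\delta)\times[0,\delta)$, problem (1.2) has a real solution with $(\mathcal A,\mathcal S_x)\in C^2$, and $\psi-\mathcal Ae^{i\mathcal S/\hbar}\to0$ uniformly there.*

*Proof.* Theorem 4.3 shows that 1 implies 2. The converse is the classical obstruction for elliptic Cauchy problems; see [Me]. Extend $\mathcal A$ evenly and $\mathcal S_x$ oddly in $t$. Since $\mathcal S_x=\mathcal A_t=0$ at $t=0$, the extension is a $C^{1,1}$ solution of an analytic quasilinear first-order system. The system is elliptic near $(x_0,0)$. Such solutions are analytic [Mo], and hence so is $A$. $\square$

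**Corollary 4.5 (Piecewise analytic data).** *Let $A$ and $S'$ be real, continuous and compactly supported. Suppose there is a finite set $\Sigma$ such that, on the closure of each component of $\mathbb R\setminus\Sigma$, they are restrictions of real-analytic functions. For each $s\in(1/2,3/2)$ there is $c'>0$ such that $\psi=\mathcal Ae^{i\mathcal S/\hbar}+O(\hbar^{s-1/2})$ on compact subsets of*
$$\{|t|<c'\min(1,\operatorname{dist}(x,\Sigma))\}.$$

*Proof.* Both functions belong to $H^s$. Theorem 4.3 applies at each $x\notin\Sigma$, with a common $B$ and with $d$ a fixed multiple of $\min(1,\operatorname{dist}(x,\Sigma))$. $\square$

## 5. Sharpness of the Estimates

In the following examples $S=0$ and $A$ vanishes on $[-1,1]$. Theorems 3.4 and 4.3 then compare $\psi(0,t)$ with zero.

**Proposition 5.1.** *Let $\tau>0$ be sufficiently small, and let $1/2\le s\le3/2$. There are amplitudes $A$, depending on $\hbar$, vanishing on $[-1,1]$, bounded by $1$ and bounded in $H^s$, such that*
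$$\liminf_{\hbar\downarrow0}\hbar^{1/2-s}|\psi(0,\tau)|>0.$$

*Proof.* Let $s>1/2$. Take $A=\hbar^s\chi(x)e^{-ix^2/(2\hbar\tau)}$, where $0\le\chi\le1$ is a nonzero function in $C_c^\infty(2,3)$. This is bounded in $H^s$. The solution of the linear equation has modulus $\hbar^{s-1/2}(2\pi\tau)^{-1/2}\int\chi$ at $(0,\tau)$.

The operator $J=x+i\hbar(t-\tau)\partial_x$ commutes with the linear equation and acts on $|\psi|^2\psi$ as a derivative does. Put
$$Q=\|\psi\|_2+\|\hbar\psi_x\|_2+\hbar^{-1}\|J\psi\|_2.$$
Then $Q(0)=O(\hbar^s)$, and
$$\|\psi\|_\infty^2\le\frac{2Q^2}{\hbar+|t-\tau|},\qquad Q'\le3\hbar^{-1}\|\psi\|^2_\infty Q.$$
Since $\hbar^{2s-1}\log(1/\hbar)\to0$, a continuity argument gives $Q\le2Q(0)$ on $[0,\tau]$. The Duhamel term is then $o(\hbar^s)$ in the norm $\|g\|_2+\|\hbar g_x\|_2$. Hence it is $o(\hbar^{s-1/2})$ uniformly.

For $s=1/2$, let $v=3/\tau$ and take the soliton
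$$\Psi=\operatorname{sech}\Big(\frac{x+3-vt}\hbar\Big)e^{i(vx+(1-v^2)t/2)/\hbar}.$$
Put $A=\zeta(x+3)\Psi(x,0)$. It is bounded in $H^{1/2}$, by the scale invariance of $\dot H^{1/2}$.

In the norm $\|g\|_2+\|(\hbar\partial_x-iv)g\|_2$, the difference $\psi-\Psi$ is initially $O(e^{-1/(2\hbar)})$. While it remains small, it grows at most like $e^{C_0t/\hbar}$, and $C_0$ is independent of $v$ by Galilean invariance. If $\tau<1/(4C_0)$, it stays exponentially small on $[0,\tau]$. Thus $|\psi(0,\tau)|\to1$. $\square$

◁ **Remark:** Below the threshold, Theorem 4.3 also fails for a fixed datum. The square barrier lies in $H^s$ for every $s<1/2$ and is constant inside its support. Jenkins and McLaughlin [JM] show that the plane wave there acquires a phase shift of order one, which (1.2) does not predict. ▷
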